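\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mean}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ov}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator*{\osc}{osc}

\title{The range of the Local Central Limit Theorem for diffusions in a static Random Medium, and the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a symmetric diffusion on $\R^d$ whose coefficients are independent of time, uniformly elliptic with arbitrary contrast, and generated locally by a Poisson process. We show that its quenched density $p_t^\omega(0,x)$ is asymptotic to a deterministic function for $|x|\ll t^{5/6}$ if $d=2$, for $|x|\ll t(\log t)^{-1/3}$ if $d=3$, and for $|x|\ll t$ if $d\geq4$. The first two scales are sharp. In the plane, at the scale $t^{5/6}$, the logarithm of the normalized density converges to the solution of the KPZ equation. The main tool is a martingale decomposition along a direction of space.
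\end{abstract}

\section{Description of the Main Results}

Let $d\geq2$ and let $\omega$ be a Poisson point process on $\R^d\times E$ with intensity $dx\otimes\nu$, where $\nu$ is a finite measure on a standard Borel space $E$ of marks. We write $\mean$ for the expectation and $\tau_x$ for the translations. The medium is $a^\omega(x):=a(\tau_x\omega)$, where $a$ is a measurable function with values in the symmetric matrices such that
\begin{itemize}
\item[$(a.1)$] for some constant $\Lambda\geq1$ we have $\Lambda^{-1}|\xi|^2\leq\langle a(\omega)\xi,\xi\rangle\leq\Lambda|\xi|^2$ for all $\omega$ and $\xi$,
\item[$(a.2)$] $a(\omega)$ depends only on the points of $\omega$ in $B(0,1)\times E$.
\end{itemize}
The diffusion $X$ with generator
\[
L^\omega u(x)=\nabla\cdot(a^\omega(x)\nabla u(x))
\]
has a continuous symmetric density $p_t^\omega(x,y)$. Under diffusive scaling it converges to a Brownian motion with a deterministic covariance $\Sigma$. After a linear change of the space and time variables we may, and do, assume that
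\begin{itemize}
\item[$(a.3)$] $\Sigma$ is the identity matrix.
\end{itemize}

The quenched local central limit theorem says that $p_t^\omega(0,x)$ is asymptotic to the gaussian kernel $k_t(x):=(2\pi t)^{-d/2}e^{-|x|^2/2t}$ when $|x|=O(\sqrt t)$. Chiarini and Deuschel \cite{CD} deduced it from the invariance principle for degenerate and unbounded ergodic media, by means of a parabolic Harnack inequality. For lattice models and weaker moment conditions see \cite{ADS,BS} and the survey \cite{And}. Under independence assumptions, the estimates in \cite{AKM,DG} bound the error by $t^{-1/2+\delta}k_{Ct}(x)$. Such a bound identifies the kernel up to distances of order $\sqrt{t\log t}$. In periodic media, on the other hand, exact asymptotics are known up to distances of order $t$ \cite{No}.

Here we find how far the local theorem extends in a random medium, and in the plane we identify what replaces it. As for sums of independent variables, the gaussian exponent has to be corrected outside the diffusive window. Set $\bar p_t(x):=\mean[p_t^\omega(0,x)]$ and
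\[
H(\theta):=\limsup_{t\to\infty}\frac1t\log\int e^{\theta\cdot x}\bar p_t(x)\,dx,\qquad I(u):=\sup_{\theta}\,\{\theta\cdot u-H(\theta)\}.
\]
We shall see that $H$ is analytic in a punctured neighborhood of the origin, with $\nabla H(\theta)=\theta+o(|\theta|)$, and that $I(u)\sim|u|^2/2$ as $u\to0$. Define
\[
W_t(x):=(2\pi t)^{d/2}e^{tI(x/t)}\,p_t^\omega(0,x),\qquad
r_d(t):=\begin{cases}t^{5/6},&d=2,\\ t(\log t)^{-1/3},&d=3,\\ t,&d\geq4.\end{cases}
\]

\begin{theorem}\label{thm:range}
Assume $(a.1)$, $(a.2)$ and $(a.3)$.
\begin{itemize}
\item[(i)] For every $m\geq1$,
\[
\lim_{\delta\to0}\limsup_{t\to\infty}\sup_{|x|\leq\delta r_d(t)}\mean\bigl[|W_t(x)-1|^m\bigr]=0.
\]
\item[(ii)] For every $\kappa>0$, almost surely,
\[
\lim_{t\to\infty}\sup_{|x|\leq t^{-\kappa}r_d(t)}|W_t(x)-1|=0.
\]
\end{itemize}
\end{theorem}

At the scale $r_d(t)$ a second effective constant appears. Let $\psi$ be the $a^\omega$-harmonic function whose gradient is stationary with mean $e_1$. Resample $\omega$ in the cube $[0,1)^d$, and call $a'$ and $\psi'$ the resulting medium and harmonic function. Let $\F_0$ be generated by $\omega$ in the cubes $z+[0,1)^d$ with $z\in\Z^d$ and $z\preceq0$ in the lexicographic order. Put
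\begin{equation}\label{eq:sigma}
\Xi:=\int_{\R^d}\nabla\psi\cdot(a^\omega-a')\nabla\psi'\,dx,\qquad\sigma^2:=\mean\bigl[\mean[\Xi\,|\,\F_0]^2\bigr].
\end{equation}
We denote by $\varrho_t$ the one-dimensional gaussian kernel and by $\mathcal Z$ the It\^o solution of
\begin{equation}\label{eq:she}
\partial_t\mathcal Z=\tfrac12\partial_y^2\mathcal Z+\sigma\mathcal Z\dot{\mathcal W},\qquad\mathcal Z(0,\cdot)=\delta_0,
\end{equation}
where $\dot{\mathcal W}$ is space-time white noise. Thus $\log\mathcal Z$ is the narrow wedge solution of the KPZ equation.

\begin{theorem}\label{thm:kpz}
Assume $(a.1)$, $(a.2)$ and $(a.3)$.
\begin{itemize}
\item[(i)] Let $d=2$. For $t>0$ and $(r,y)\in\R^2$ set $t_\eps:=\eps^{-6}t$ and $x_\eps:=t_\eps\nabla H(\eps e_1)+\eps^{-3}(r,y)$, so that $|x_\eps|\sim t^{1/6}r_2(t_\eps)$. Then, as $\eps\to0$,
\[
\frac{p^\omega_{t_\eps}(0,x_\eps)}{\bar p_{t_\eps}(x_\eps)}\longrightarrow\frac{\mathcal Z(t,y)}{\varrho_t(y)}
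\]
in the sense of finite dimensional distributions in $(t,r,y)$.
\item[(ii)] Let $d=3$ and let $b>0$ be small enough. Set $t_\eps:=\eps^{-2}\exp(b\eps^{-3})$ and $x_\eps:=t_\eps\nabla H(\eps e_1)$, so that $|x_\eps|\sim b^{1/3}r_3(t_\eps)$. Then $W_{t_\eps}(x_\eps)$ is bounded in $L^6$, its mean tends to one, and the lower limit of its variance is at least $c\sigma^2b$ for some $c>0$.
\end{itemize}
\end{theorem}

In Appendix \ref{app:sigma} we check that $\sigma>0$ for Poissonian spherical inclusions. For such a medium no deterministic function is asymptotic to $p_t^\omega(0,x)$ at the scale $r_d(t)$ when $d=2,3$, so Theorem \ref{thm:range} is sharp in these dimensions.

\paragraph{The method.} A path with small velocity $\eps=|x|/t$ looks Brownian below the length $1/\eps$ and ballistic above it. The conductivity of a box of side $1/\eps$ fluctuates by $\eps^{d/2}$. One may therefore expect a directed polymer of length $\eps^2t$, with $d-1$ transversal dimensions and disorder of strength $\eps^{d/2}$. This predicts the scales $r_d(t)$.

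For media that are independent in time, the appearance of the KPZ equation in moderate deviations was predicted in \cite{BL} and proved in \cite{DDP}; see \cite{DHP} for recent work in the marginal dimension. There the averaged process is Markovian and time provides a filtration. A static medium has neither property. The path returns to places it has already seen, and the disorder is not small on the microscopic scale. To our knowledge no KPZ limit was known for this model.

We reveal the medium cube by cube in the direction of travel. By Duhamel's formula, the effect of resampling a cube is a product of the gradients of two caloric functions. The large-scale Lipschitz estimate bounds the gradients by the functions themselves. A hitting time argument then bounds one function by a quantity depending only on the medium to the left of the cube, and the other by a quantity depending only on the medium to its right. This gives a closed inequality for each moment. To leading order, the same decomposition is the mild form of \eqref{eq:she} with the \emph{averaged} kernel as propagator, so no renormalization constant has to be computed. The averaged kernel is analyzed separately, through a renewal equation that is uniform in $\eps$.

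Several ingredients come from earlier work. Resampling estimates are a basic tool of quantitative homogenization \cite{GO}, and the lexicographic martingale, with a variance of the form \eqref{eq:sigma}, was used for the effective conductance in \cite{BSW}. Our cut times are a version of the regeneration times of \cite{SZ,Sh,GMP}. The renewal analysis follows the Ornstein--Zernike scheme, which Ioffe and Velenik \cite{IV} applied to walks in a weak static potential in $d\geq4$. The last step, the convergence of a chaos series, follows \cite{AKQ,CSZ}.

\begin{remark}
Our assumptions on the medium are much stronger than those of \cite{CD}, and we do not treat degenerate coefficients. The gain is in the range of $x$. No smoothness of $a^\omega$, no isotropy and no smallness of $\Lambda$ is required.
\end{remark}

\begin{remark}
If $\sigma>0$, the fluctuations of $\log\mathcal Z(t,0)$ are of order $t^{1/3}$ and asymptotically Tracy--Widom as $t\to\infty$ \cite{ACQ}. Theorem \ref{thm:kpz} transfers this to $\log p^\omega$ as an iterated limit. We make no such claim at a fixed nonzero velocity.
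\end{remark}

Section 2 introduces the rescaled model and collects the inequalities we need. Section 3 treats the averaged kernel, and Section 4 the moments of the random kernel. Both theorems are proved in Section 5.

\section{Rescaled Model and Local inequalities}

Fix a small vector $\theta\neq0$ and put $\eps:=|\theta|$. Rotations preserve our assumptions, so we choose coordinates in which $\theta=\eps e_1$. From now on
\[
a(x):=a^\omega(x/\eps),\qquad p_t(x,y):=\eps^{-d}p^\omega_{t/\eps^2}(x/\eps,y/\eps),
\]
$X$ is the corresponding diffusion, and $\psi(x)$ stands for $\eps\psi(x/\eps)$. The value $\eps=0$ refers to the constant medium $\frac12\mathrm{Id}$.

\paragraph{Notation.} We write $\|\cdot\|_m$ for the $L^m$ norm of a random variable, and $\|u\|_{2,B}:=(|B|^{-1}\int_B|u|^2)^{1/2}$. The constants $c,C$, and those implied by $\lesssim$, may depend on the law of the original medium and on parameters declared to be fixed. They never depend on $\theta$. We always take $\eps$ small enough. Until Section \ref{sec:critical}, all limits as $\eps\to0$ are uniform in the direction of $\theta$.

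\subsection{Caloric functions}

For $j\geq2$ let $p^j(x,\cdot)$ be the density at time one of the diffusion started at $x$ and killed on leaving $B(x,j)$. We use the following known facts.

\begin{itemize}
\item[$(f.1)$] \emph{Gaussian bounds} \cite{Ar}. We have $k_{ct}(y-x)\lesssim p_t(x,y)\lesssim k_{Ct}(y-x)$, and $p^2(x,y)\geq c_0$ for $|y-x|\leq3/2$. The constants are positive and depend only on $d$ and $\Lambda$.

\item[$(f.2)$] \emph{Harnack inequality and H\"older continuity} \cite{Mo}, applied in each space variable. For $t\geq1$, $x\in\R^d$ and $\rho\leq1$, let $Q_\rho$ be the set of $(t',y,y')$ with $|t'-t|\leq\rho^2/2$, $|y|\leq\rho$ and $|y'-x|\leq\rho$. Then, for some $\alpha\in(0,1)$,
\[
\sup_{Q_1}p\lesssim\inf_{|y|,|y'-x|\leq1}p_{t+2}(y,y'),\qquad\osc_{Q_\rho}p\lesssim\rho^\alpha\sup_{Q_1}p.
\]
Moreover, if $u$ is caloric in $(s-r^2,s+r^2)\times B(w,r)$, then $|\partial_su(s,w)|\lesssim r^{-2}\sup|u|$. This follows from the energy estimate for $\partial_su$, which is again caloric, and from local boundedness.

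\item[$(f.3)$] \emph{Homogenization} \cite{JKO}, combined with H\"older continuity. Almost surely, as $\eps\to0$, $p_t(x,y)\to k_t(y-x)$ locally uniformly in $(t,x,y)$, and $p^j(0,\cdot)$ converges in $L^1(\R^d)$ to its Brownian counterpart.

\item[$(f.4)$] \emph{Large-scale Lipschitz estimate} \cite{AS}, \cite[Chapters 3 and 4]{AKM}. There is a random variable $\X$ with moments of all orders such that
\[
\|\nabla u\|_{2,B(0,2d\eps)}\leq\X\|\nabla u\|_{2,B(0,r)}
\]
for all $\eps>0$, $r\geq2d\eps$ and all $a$-harmonic $u\in H^1(B(0,r))$. Furthermore $\|\nabla\psi\|_{2,B(0,2d\eps)}$, which does not depend on $\eps$, has moments of all orders, and $\sup_{|w|\leq1}|\psi(w)-\psi(0)-w_1|\to0$ in every $L^m$.
\end{itemize}

\subsection{Lipschitz inequalities}

We need $(f.4)$ with a right hand side and with a constant that is local. Set $D_z:=B(z,2d\eps)$.

\begin{lemma}\label{lem:lip}
For every $z$ there is a function $\X_z$ of $a|_{B(z,1)}$, with all moments bounded uniformly in $\eps$ and $z$, with the following property. If $0<r\leq1/2$ and $\nabla\cdot a\nabla u=g$ in $B:=B(z,r+4d\eps)$, then
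\[
\|\nabla u\|_{2,D_z}\lesssim\X_z\Bigl(r^{-1}\sup_B|u|+r\sup_B|g|\Bigr).
\]
\end{lemma}
\begin{proof}
Let $r_k:=2^{k+1}d\eps$ and $B_k:=B(z,r_k)$. Let $\X_z\geq1$ be the best constant in $\|\nabla u\|_{2,B_0}\leq\X_z\|\nabla u\|_{2,B_k}$, over all $k$ with $r_k\leq1$ and all $u$ which are $a$-harmonic in $B_k$. It is local, and $(f.4)$ bounds its moments.

Let $K\geq0$ be the largest integer with $2r_K\leq r+4d\eps$. By Caccioppoli's inequality,
\[
\|\nabla u\|_{2,B_K}^2\lesssim r^{-2}\sup_B|u|^2+\sup_B|u|\sup_B|g|.
\]
This settles the case $K=0$. If $K\geq1$, then $r_K\leq r$. Let $u_k\in H^1_0(B_k)$ solve $\nabla\cdot a\nabla u_k=g$, so that $\|\nabla u_k\|_{2,B_k}\lesssim r_k\sup_B|g|$. Write $u=(u-u_K)+\sum_{k<K}(u_{k+1}-u_k)+u_0$. The first term is harmonic in $B_K$ and $u_{k+1}-u_k$ is harmonic in $B_k$. Apply the definition of $\X_z$ to each of them and sum.
\end{proof}

\subsection{Martingale inequalities}

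For $z\in\eps\Z^d$ let $\omega_z$ be the rescaled point process in the cube $z+[0,\eps)^d$. These variables are independent. A superscript $z$ indicates that $\omega_z$ has been replaced by an independent copy. In particular $a^z=a$ outside $D_z$. For $z\in\eps\Z^d$ and $x\in\R^d$ set
\[
\F_z:=\sigma(\omega_{z'}:z'\preceq z),\qquad\G_x^\pm:=\sigma(\omega_{z'}:\pm(z_1'-x_1)\geq2).
\]
Every square integrable $F$ satisfies $F-\mean F=\sum_z\Delta_zF$, where the $\Delta_zF:=\mean[F-F^z\,|\,\F_z]$ are martingale differences. For fixed $m\geq2$ and any set $S$ of cubes, Burkholder's inequality gives
\begin{equation}\label{eq:burk}
\|F-\mean F\|_m^2\lesssim\sum_z\|\Delta_zF\|_m^2,\qquad
\bigl\|F-\mean[F\,|\,\omega_z,\,z\notin S]\bigr\|_m^2\lesssim\sum_{z\in S}\|F-F^z\|_m^2.
\end{equation}

\subsection{Convolution inequalities}

Let $v$ be a vector with $|v-e_1|\leq1/2$; it will be chosen in Section 3. For $t\geq0$ define
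\[
h_t(x):=(1+t)^{-d/2}\Bigl(1+\frac{|x-vt|}{\sqrt{1+t}}\Bigr)^{-2d-2},
\]
and define $\tilde h_t$ in the same way with the exponent $-d-1$ in place of $-2d-2$. Directly from the definition,
\begin{equation}\label{eq:temp}
h_{s'}(y)\lesssim(1+|s-s'|+|z-y|)^C\,h_s(z).
\end{equation}
The expected overlap of two independent paths of length $T$ is measured by
\[
\Ov(T):=\int_0^T(1+s)^{(1-d)/2}\,ds.
\]
For large $T$ it is of order $\sqrt T$, $\log T$ or $1$, according as $d=2$, $d=3$ or $d\geq4$. Given $t$, we write $\bar s:=s\wedge(t-s)$ and $\chi_T(s):=(1+\bar s^{-1/2})e^{-\bar s/T}$, allowing $T=\infty$ in this notation.

\begin{lemma}\label{lem:conv}
For $t,T\geq1$ and $x\in\R^d$,
\[
\eps^d\sum_{z\in\eps\Z^d}\Bigl(\int_0^t\chi_T(s)h_s(z)h_{t-s}(x-z)\,ds\Bigr)^2\lesssim\Ov(T)\,h_t(x)^2.
\]
The same holds for $\tilde h$.
\end{lemma}
\begin{proof}
One of the two factors $h_s(z)$ and $h_{t-s}(x-z)$ is at most $Ch_t(x)$. If $|x-vt|\leq\sqrt{1+t}$, it is the one with the larger time. Otherwise it is the one with the larger of the distances $|z-vs|$ and $|x-z-v(t-s)|$. Hence the product is at most $Ch_t(x)(h_s(z)+h_{t-s}(x-z))$. By symmetry it is enough to bound $\eps^d\sum_z(\int_0^t\chi_Th_s(z)\,ds)^2$ on a translate of the lattice.

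Splitting into dyadic ranges of $1+s'$ gives $\sup_z\int_s^t\chi_\infty(s')h_{s'}(z)\,ds'\lesssim(1+s)^{(1-d)/2}$. Also $\eps^d\sum_zh_s(z)\lesssim1$. Expanding the square and ordering the two times, we get the bound $C\int_0^t\chi_T(s)(1+s)^{(1-d)/2}ds\lesssim\Ov(T)$. We only used that the decay exponent exceeds $d$.
\end{proof}

\section{Estimates for the averaged kernel}

\subsection{Paths and cut times}

Put $p^0:=0$ and $p^1(x,y):=c_01_{B(e_1,1/2)}(y-x)$, and let $P_j:=p^j-p^{j-1}$ for $j\geq1$. By $(f.1)$ and the strong Markov property,
\[
0\leq P_j(x,y)\lesssim e^{-cj^2}1_{\{|y-x|\leq j+1\}},\qquad\sum_jP_j=p_1.
\]
So there is a Markov chain $(Y_n,J_n)$ which steps from $x$ to $y$ with label $j$ with density $P_j(x,y)$, and $(Y_n)$ has the law of $(X_n)$. We write $Y_n^1$ for the first coordinate, and $\mathbf E$ for the expectation over both the medium and the chain started at the origin. We call $j+1$ the \emph{size} of a step. In every medium, and from every starting point, the sum $R$ of the sizes of $n$ consecutive steps satisfies
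\begin{equation}\label{eq:crude}
E[e^{\beta R}]\leq e^{C(1+\beta^2)n},\qquad\beta>0.
\end{equation}

The \emph{shadow} of a step from $x$ to $y$ is the interval $[x_1,y_1]$ if $j=1$, and $[x_1-j-1,x_1+j+1]$ if $j\geq2$. It contains $x_1$ and $y_1$. The weight $P_j(x,y)$ depends only on the Poisson points whose first coordinate lies in the shadow. For a path of $n$ steps, $i\in\{0,\dots,n\}$ is a \emph{cut time} if the shadows of the first $i$ steps lie in $(-\infty,Y_i^1]$ and all the other shadows lie in $[Y_i^1,\infty)$. Let $N_n$ be the event that the first $n$ steps form a path with no cut time in $\{1,\dots,n-1\}$.

\begin{proposition}\label{prop:gap}
There is $\delta>0$ such that, for all small $\eps\geq0$ and all $n$,
\[
\mathbf E\bigl[e^{Y_n^1-n/2+\delta|Y_n|};N_n\bigr]\lesssim e^{-2\delta n}.
\]
\end{proposition}
\begin{proof}
By H\"older's inequality and \eqref{eq:crude}, it suffices to prove $\mathbf E[e^{Y_n^1-n/2};N_n]\lesssim e^{-cn}$.

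\emph{Step 1: blocks.} Divide the path into blocks of $M$ steps. The block from time $kM$ to time $(k+1)M$ is \emph{good} if
\begin{itemize}
\item its shadows lie to the right of $Y^1_{kM}-M/8$, and $Y^1_{(k+1)M}\geq Y^1_{kM}+M/8$;
\item some time $i$ strictly inside it is a cut time of the path stopped at $(k+1)M$, and $Y_i^1\leq Y^1_{(k+1)M}-M/4$.
\end{itemize}
All other blocks, including a last incomplete one, are bad. The score $\mathsf s_k$ of a block is $M/8$ if it is good and $-R_k$ if it is bad, where $R_k$ is the sum of the sizes of its steps.

We claim that $\sum_k\mathsf s_k\leq0$ on $N_n$. Suppose the sum is positive, and let $k$ be the last index minimizing $\sum_{l<k}\mathsf s_l$. Then $\sum_{l=k}^{k'}\mathsf s_l>0$ for all $k'\geq k$. In particular block $k$ is good. Its time $i$ satisfies
\[
Y^1_{k'M}\geq Y_i^1+M/8+\sum_{l=k}^{k'-1}\mathsf s_l,\qquad k'>k.
\]
Whether block $k'$ is good or bad, its shadows therefore lie to the right of $Y_i^1$. Thus $i$ is a cut time of the whole path, which proves the claim.

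\emph{Step 2: coupling in one block.} Let $S_n\geq Y_n^1$ be the rightmost point of the first $n$ shadows, with $S_0=0$. Condition on the path up to time $kM$ and on the Poisson points to the left of $S_{kM}$. The weight of that path does not involve the points to the right of $S_{kM}$, so these still form a Poisson process. Translate space and time so that $kM=0$ and $S_{kM}=0$. The block then starts at some $x$ with $x_1\leq0$. We denote the conditional expectation by $\mathbf E'$, the score by $\mathsf s$ and the total size by $R$. Note that $0\leq S_M\leq R$.

Let $K:=M^{2/3}$. We construct i.i.d.\ steps $(\zeta_i,J_i')$ with the law corresponding to $\eps=0$, using at each time a maximal coupling with the actual step in the given medium. If $y_1\geq K$ and $j+1\leq K$, then $P_j(y,\cdot)$ depends only on unexplored points. By $(f.3)$ and stationarity, its expected $L^1$ distance from the Brownian kernel tends to zero uniformly in $y$. For $i\geq1$ the density of $Y_i$ is bounded by the deterministic gaussian in $(f.1)$. Hence, for $\eps\leq\eps(M)$, outside an event of probability $CMe^{-cK^2}$,
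\begin{equation}\label{eq:couple}
\text{all sizes are at most $K$, and step $i$ equals $(\zeta_i,J_i')$ whenever $Y^1_{i-1}\geq K$.}
\end{equation}
Let $G$ be the event that \eqref{eq:couple} holds and that the first $\kappa M$ steps, as well as the last $\kappa M$ steps, have total size at most $M/20$. Apply \eqref{eq:crude} with $\beta=\kappa^{-1/2}$, and then the Cauchy--Schwarz inequality. For a small constant $\kappa\leq1/100$ and all large $M$ we get
\[
\mathbf E'[e^{S_M-M/2};G^c]\leq e^{-M}.
\]

\emph{Step 3: the weight of one block.} Let $l'\in\{0,\dots,M\}$ be the first time at which $Y^1$ is maximal. Let $l\leq l'$ be the smallest time such that $Y_i^1\geq K$ for all $l\leq i<l'$. On $G$ we have $Y_l^1\leq2K$, and the steps between $l$ and $l'$ are the i.i.d.\ ones. So $S_M\leq3K+B_{l,l'}$, where $B_{l,n}:=\sum_{l<i\leq n}\zeta_i^1$ is a sum of standard gaussian variables. For deterministic $l\leq l'$ let $\mathbf Q_{l,l'}$ be the probability with density $e^{B_{l,l'}-(l'-l)/2}$. For any event $F$,
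\begin{equation}\label{eq:tilt}
\mathbf E'[e^{S_M-M/2};G\cap F]\leq e^{3K}\sum_{l\leq l'}e^{-(M-l'+l)/2}\,\mathbf Q_{l,l'}\bigl(G\cap F\cap\{\text{the two times are }l,l'\}\bigr).
\end{equation}
In particular $\mathbf E'[e^{S_M-M/2}]\leq Ce^{3K}$.

Now let $F$ be the event that the block is bad. The terms with $M-l'+l\geq\kappa M$ are exponentially small. Consider one of the other terms. Under $\mathbf Q_{l,l'}$ the steps $(\zeta_i,J_i')$, $l<i\leq l'$, are i.i.d.\ with mean displacement $e_1$. By Lemma \ref{lem:iid} and a gaussian bound, outside an event of probability $Ce^{-cM}$ they form a path with a cut time $i\in[M/3,M/2]$, and $|B_{l,n}-(n-l)|\leq M/100$ for $l\leq n\leq l'$.

If in addition $G$ holds and the two times are $l,l'$, then $M/4\leq Y_i^1\leq3M/5$. The shadows of the first $l$ steps lie within $M/20$ of $x_1\leq0$. Those between $l$ and $l'$ lie in $[0,\infty)$. The later ones, and the point $Y_M^1$, lie to the right of $9M/10$. So the block is good. We conclude from \eqref{eq:tilt} that
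\[
\mathbf E'[e^{S_M-M/2};\text{bad}]\leq e^{-cM}
\]
for all large $M$, with $c$ independent of $M$. By H\"older's inequality and \eqref{eq:crude} there is $\gamma>0$, also independent of $M$, with $\mathbf E'[e^{S_M-M/2+\gamma R};\text{bad}]\leq e^{-cM/2}$. We can now fix $M$ so that
\[
\mathbf E'[e^{S_M-M/2-\gamma\mathsf s}]\leq Ce^{3K-\gamma M/8}+e^{-cM/2}\leq\tfrac12.
\]
Iterate this over the complete blocks and use \eqref{eq:crude} for the last one. By Step 1,
\[
\mathbf E[e^{Y_n^1-n/2};N_n]\leq\mathbf E\bigl[e^{S_n-n/2-\gamma\sum_k\mathsf s_k}\bigr]\lesssim2^{-n/M}.\qedhere
\]
\end{proof}

\subsection{The renewal equation}

For $\zeta\in\mathbb C^d$ set $\Phi_n(\zeta):=\mathbf E[e^{Y_n^1-n/2+\zeta\cdot Y_n}]$.

\begin{proposition}\label{prop:renewal}
There are $\delta_0,c>0$ and analytic functions $A_\eps,\phi_\eps$ on $\{|\zeta|<3\delta_0\}$ such that, for small $\eps$,
\begin{align*}
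\Phi_n(\zeta)&=A_\eps(\zeta)e^{n\phi_\eps(\zeta)}+O(e^{-cn}),&&|\zeta|<3\delta_0,\\
\Phi_n(\zeta)&=O(e^{-cn}),&&|\mathrm{Re}\,\zeta|\leq c,\quad|\mathrm{Im}\,\zeta|\geq\delta_0.
\end{align*}
As $\eps\to0$ we have $A_\eps\to1$ and $\phi_\eps(\zeta)\to\zeta_1+\zeta\cdot\zeta/2$ uniformly.
\end{proposition}
\begin{proof}
Consider four classes of paths. The class $\mathsf N$ consists of paths with no cut time. In $\mathsf L$ the only cut time is the final time, and in $\mathsf R$ it is the initial time. The class $\mathsf B$ consists of paths of positive length whose cut times are exactly these two.

Every path outside $\mathsf N$ is, in a unique way, the concatenation of a path in $\mathsf L$, some paths in $\mathsf B$ and a path in $\mathsf R$. Conversely, the cut times of any such concatenation are its junctions. The shadows of distinct pieces do not overlap. By independence and stationarity, the averaged weight of the path is the product of the averaged weights of the pieces.

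Denote by the same letters the generating functions
\[
\mathsf B(s,\zeta):=\sum_ns^n\,\mathbf E[e^{Y_n^1-n/2+\zeta\cdot Y_n};\text{ the first $n$ steps form a path in }\mathsf B],
\]
and so on. For small $|s|$ we get
\begin{equation}\label{eq:oz}
\sum_ns^n\Phi_n(\zeta)=\mathsf N+\frac{\mathsf L\,\mathsf R}{1-\mathsf B}.
\end{equation}
By Proposition \ref{prop:gap}, the four functions are analytic and uniformly bounded for $|s|<e^\delta$, $|\mathrm{Re}\,\zeta|<\delta$. By $(f.1)$ and $(f.3)$, the averaged law of the first $n$ steps converges in total variation as $\eps\to0$. Together with \eqref{eq:crude} and Proposition \ref{prop:gap}, this shows that the four functions converge uniformly on that domain.

Let $\eps=0$. The left side of \eqref{eq:oz} is then $(1-se^{\zeta_1+\zeta\cdot\zeta/2})^{-1}$. Its pole forces $\mathsf B(1,0)=1$. So $\mathsf B$ is the transform of a probability measure and $\partial_s\mathsf B(1,0)\geq1$. A single step with label $1$ belongs to $\mathsf B$. Hence, for $|s|\leq1$ and $\xi\in\R^d$,
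\[
\mathrm{Re}\,(1-\mathsf B(s,i\xi))\geq c\int_{B(e_1,1/2)}\bigl(1-\mathrm{Re}(se^{i\xi\cdot y})\bigr)\,dy.
\]
This is bounded away from zero outside each neighborhood of $(s,\xi)=(1,0)$. In particular, for some $\delta_1\in(0,\delta)$, the simple zero $s=1$ is the only zero of $1-\mathsf B(\cdot,0)$ in $\{|s|\leq e^{\delta_1}\}$.

For small $\delta_0$, small $\eps$ and $|\zeta|<3\delta_0$, Rouch\'e's theorem shows that $1-\mathsf B(\cdot,\zeta)$ has exactly one zero $e^{-\phi_\eps(\zeta)}$ in this disc, and it is bounded away from zero on the boundary. The residue theorem gives the first formula. The zero and the residue converge to their values at $\eps=0$.

Finally, $\mathsf B$ is uniformly Lipschitz on smaller domains. So for some small $c$ we have $|1-\mathsf B|\geq c$ when $|\mathrm{Im}\,\zeta|\geq\delta_0$, $|\mathrm{Re}\,\zeta|\leq c$ and $|s|\leq e^c$. Cauchy's estimate gives the second formula.
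\end{proof}

We now fix
\[
\lambda:=\tfrac12+\phi_\eps(0)\to\tfrac12,\qquad v:=\nabla\phi_\eps(0)\to e_1.
\]
By $(f.1)$, the upper limit that defines $H$ may be taken along multiples of $\eps^{-2}$. Therefore $H(\eps(e_1+\zeta))=\eps^2(\frac12+\phi_\eps(\zeta))$ for small real $\zeta$. Thus $H$ is analytic near $\theta$, and
\begin{equation}\label{eq:H}
H(\theta)=\eps^2\lambda,\qquad\nabla H(\theta)=\eps v.
\end{equation}
By $(f.1)$ we also have $c|\theta|^2\leq H(\theta)\leq C|\theta|^2$ on $\R^d$. So for small $u\neq0$ the supremum defining $I(u)$ is attained at a small $\theta\neq0$, where $\nabla H(\theta)=u$. By \eqref{eq:H}, $|\theta|\sim|u|$ and $I(u)\sim|u|^2/2$.

\subsection{Bounds for the tilted kernel}

Fix a smooth probability density $f$ supported in $B(0,\rho)$, where $\rho\leq1$. Define the tilted kernel and its smoothed version by
\[
q_t(x,y):=e^{y_1-x_1-\lambda t}p_t(x,y),\qquad Z_t(x,y):=\iint f(x'-x)\,q_t(x',y')\,f(y'-y)\,dx'dy'.
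\]
Put $Z_t(x):=Z_t(0,x)$, $\bar Z_t(x):=\mean Z_t(x)$ and $\bar q_t(x):=\mean q_t(0,x)$. By $(f.2)$, for $t\geq1$,
\begin{equation}\label{eq:harnack}
\sup_{Q_1}q\lesssim Z_{t+2}(x),\qquad\sup_{Q_\rho}|q-Z_t(x)|\lesssim\rho^\alpha Z_{t+2}(x),
\end{equation}
with constants independent of $f$.

\begin{corollary}\label{cor:annealed}
For $t\geq1$ we have $\bar q_t+\bar Z_t\lesssim h_t$, with a constant independent of $f$. The bound on $\bar Z_t$ holds for all $t>0$ if the constant may depend on $f$. As $\eps\to0$ and the integer $n\to\infty$, in any manner,
\begin{equation}\label{eq:allt}
\sup_y\bigl|n^{d/2}\bar Z_n(vn+\sqrt n\,y)-k_1(y)\bigr|\to0.
\end{equation}
\end{corollary}
\begin{proof}
With $\hat f(\zeta):=\int e^{\zeta\cdot x}f(x)\,dx$ we have
\[
\int e^{\zeta\cdot(x-vn)}\bar Z_n(x)\,dx=\hat f(\zeta)\hat f(-\zeta)\,\Phi_n(\zeta)\,e^{-n\phi_\eps(0)-nv\cdot\zeta}.
\]
For $|\zeta|\leq2\delta_0$, Cauchy's estimates give $\phi_\eps(\zeta)-\phi_\eps(0)-v\cdot\zeta=\zeta\cdot\zeta/2+o(1)|\zeta|^2$ as $\eps\to0$. Take $\zeta=\eta+i\xi$ with $|\eta|\leq n^{-1/2}$ and $n$ large. By Proposition \ref{prop:renewal}, the transform is at most $C(e^{-n|\xi|^2/4}+e^{-cn}(1+|\xi|)^{-d-1})$. Fourier inversion with $\eta$ parallel to $x-vn$ gives
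\[
\bar Z_n(x)\lesssim n^{-d/2}e^{-|x-vn|/\sqrt n}.
\]
Inversion with $\eta=0$ and dominated convergence give \eqref{eq:allt}. The bound on $\bar q_t$ follows from \eqref{eq:harnack} and \eqref{eq:temp} for large $t$, using one particular $f$, and from $(f.1)$ for bounded $t\geq1$. Averaging it gives the bound on $\bar Z_t$. For $t<1$ use $(f.1)$.
\end{proof}

\section{Estimates for the random kernel}

\subsection{Resampling one cube}

Fix $t\geq1$ and $x\in\R^d$, and set
\[
u_s(w):=\int f(y)q_s(y,w)\,dy,\qquad u_s^*(w):=\int q_s(w,y)f(y-x)\,dy.
\]
The functions $e^{\lambda s-w_1}u_s(w)$ and $e^{\lambda s+w_1}u_s^*(w)$ are caloric, with smooth compactly supported initial data. Differentiating $\int u_s\,u^{*,z}_{t-s}\,dw$ in $s$ gives Duhamel's formula
\begin{equation}\label{eq:duhamel}
Z_t(x)-Z_t^z(x)=\eps^d\int_0^t\mathcal D(s,z)\,ds,
\end{equation}
where
\[
\mathcal D(s,z):=-\eps^{-d}\int_{D_z}\nabla(e^{z_1-w_1}u_s)\cdot(a-a^z)\nabla(e^{w_1-z_1}u^{*,z}_{t-s})\,dw.
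\]
The next lemma separates the two factors. Let $\mathcal C(s,z)$ be the set of $(s',w)$ with $s'>0$, $|s'-s|\leq1$ and $|w-z|\leq1$.

\begin{lemma}\label{lem:dec}
There are a $\G_z^-$-measurable variable $U(s,z)$ and a $\G_z^+$-measurable variable $V(s,z)$ such that $u\leq U(s,z)$ and $u^*\vee u^{*,z}\leq V(s,z)$ on $\mathcal C(s,z)$. Moreover, let $m,A\geq1$ and $T\in[1,\infty]$. If $\|q_n(0,\cdot)\|_m\leq Ae^{n/T}h_n$ for all integers $2\leq n\leq s+3$, then
\[
\|U(s,z)\|_m\lesssim Ae^{s/T}h_s(z),\qquad\|V(s,z)\|_m\lesssim Ae^{s/T}h_s(x-z).
\]
\end{lemma}
\begin{proof}
Put $\ell:=z_1-3$ and $\Gamma_r(w):=\exp(-r_+/4-c|w|^2/(1+r_+))$, where $c$ may decrease from line to line. Let $(s',w)\in\mathcal C(s,z)$. For a starting point $y$ with $y_1\geq\ell$, the factor $e^{w_1-y_1}$ is at most $e^4$. By $(f.1)$, such points contribute at most $C\Gamma_s(z)$ to $u_{s'}(w)$.

For the other starting points let $\tau$ be the hitting time of the hyperplane $\{w_1=\ell\}$. Writing $\mathrm P_{y'}$ for the law of $X$ started at $y'$, define
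\[
\pi(dr,dy):=\int_{\{y_1'<\ell\}}f(y')\,e^{\ell-y_1'-\lambda r}\,\mathrm P_{y'}(\tau\in dr,X_\tau\in dy)\,dy'.
\]
This measure depends only on $a$ in $\{w_1\leq\ell\}$, so it is $\G_z^-$-measurable. By the strong Markov property, these starting points contribute $\int_{\{r<s'\}}q_{s'-r}(y,w)\,\pi(dr,dy)$. Here $2\leq w_1-y_1\leq4$, so $(f.1)$ gives $q_{s'-r}(y,w)\lesssim\Gamma_{s-r}(z-y)$. We may therefore take
\[
U(s,z):=C\Gamma_s(z)+C\int_{\{r\leq s+1\}}\Gamma_{s-r}(z-y)\,\pi(dr,dy).
\]
In the other direction, the strong Markov property and the lower bound in $(f.1)$ give
\[
\pi\bigl([n,n+1)\times(y+[0,1)^d)\bigr)\lesssim u_{n+2}(y),\qquad n\geq0,\ y\in\Z^d.
\]
Hence
\[
U(s,z)\lesssim\Gamma_s(z)+\sum_{0\leq n\leq s+1}\sum_{y\in\Z^d}\Gamma_{s-n}(z-y)\,u_{n+2}(y).
\]
Take $L^m$ norms and use stationarity, \eqref{eq:temp} and the exponential decay of $\Gamma$. This gives the bound on $U$.

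Since $p$ is symmetric, the same argument applies to $u^*$, with the diffusion started near $x$ and the hyperplane $\{w_1=z_1+3\}$. The resulting variable $V$ is unchanged when $\omega_z$ is resampled, so it also bounds $u^{*,z}$.
\end{proof}

Apply Lemma \ref{lem:lip} to $e^{z_1-w_1}u_s$ with $r=\frac14(1\wedge\sqrt s)$. The right hand side $g$ is the time derivative of a caloric function, so $(f.2)$ bounds it by $Cr^{-2}U(s,z)$. Doing the same for the second factor, we obtain
\begin{equation}\label{eq:key}
|\mathcal D(s,z)|\lesssim\chi_\infty(s)\;U(s,z)\cdot\X_z\X_z^z\cdot V(t-s,z).
\end{equation}
The three random factors depend on disjoint sets of cubes and are independent. The first is $\F_z$-measurable. The last is independent of $\F_z$ and the middle factor jointly.

\subsection{Moment bounds}

\begin{proposition}\label{prop:mom}
Fix $m\geq2$. There is $c_m>0$ such that, if $T\geq1$ and $\eps^d\Ov(T)\leq c_m$, then for all $t\geq1$ and $x\in\R^d$
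\begin{align}
\|q_t(0,x)\|_m&\lesssim e^{t/T}h_t(x),\label{eq:mom}\\
\|Z_t(x)-\bar Z_t(x)\|_m&\lesssim(\eps^d\Ov(T))^{1/2}\,e^{t/T}h_t(x).\label{eq:var}
\end{align}
\end{proposition}
\begin{proof}
For $t_0\geq1$ let
\[
A(t_0):=1+\sup_{1\leq t\leq t_0}\sup_x\frac{\|q_t(0,x)\|_m}{e^{t/T}h_t(x)}.
\]
It is finite by $(f.1)$. The semigroup property, $(f.1)$ and \eqref{eq:temp} give $A(t_0+5)\lesssim A(t_0)$.

Let $1\leq t\leq t_0+2$. When we condition \eqref{eq:key} on $\F_z$, the factor $V$ is replaced by its mean. By Corollary \ref{cor:annealed} and Lemma \ref{lem:dec} with $m=1$ and $T=\infty$, this mean is at most $Ch_{t-s}(x-z)$. The two remaining factors are independent, so no integrability is lost, and
\[
\|\Delta_zZ_t(x)\|_m\lesssim\eps^dA(t_0)\int_0^t\chi_\infty(s)\,e^{s/T}h_s(z)h_{t-s}(x-z)\,ds.
\]
Since $\chi_\infty(s)e^{s/T}\leq\chi_T(s)e^{t/T}$, inequality \eqref{eq:burk} and Lemma \ref{lem:conv} yield
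\[
\|Z_t(x)-\bar Z_t(x)\|_m\lesssim A(t_0)\,(\eps^d\Ov(T))^{1/2}e^{t/T}h_t(x).
\]
By \eqref{eq:harnack} and Corollary \ref{cor:annealed}, it follows that $A(t_0)\leq C+C(\eps^d\Ov(T))^{1/2}A(t_0)$, with $C$ independent of $t_0$ and $T$. For small $c_m$ the last term can be absorbed, and both inequalities follow.
\end{proof}

\subsection{Oscillation and dependence on the medium}

In the next two lemmas we fix $m\geq2$ and $L\geq1$. We assume that $T\geq1$, $\eps^d\Ov(T)\leq c_m$ and $1\leq t\leq LT$.

\begin{lemma}\label{lem:flat}
Fix $1\leq m'<m$. As $\eps\to0$ and $t\to\infty$, uniformly in $x$,
\[
\Bigl\|\sup_{|r|,|y|,|y'|\leq1}|q_{t+r}(y,x+y')-q_t(0,x)|\Bigr\|_{m'}=o(t^{-d/2}).
\]
In particular $\|q_t(0,x)-Z_t(x)\|_{m'}=o(t^{-d/2})$, and \eqref{eq:allt} holds for real times in this range.
\end{lemma}
\begin{proof}
Fix $M\geq2$, put $g(w):=k_M(w-Me_1)$, and write
\[
q_{t+r}(y,x+y')=\iint q_M(y,w)\,q_{t-2M}(w,x-w')\,q_{M+r}(x-w',x+y')\,dw\,dw'.
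\]
Replacing the outer factors by $g(w)$ and $g(w')$ gives a quantity independent of $r,y,y'$. Let $e(w)$ and $e^*(w')$ be the suprema over $r,y,y'$ of the errors made in these two factors. By \eqref{eq:mom} and H\"older's inequality, the supremum of the total error has $L^{m'}$ norm at most $Ct^{-d/2}(\eta+\eta^2)$. Here $\eta:=\int(\|e(w)\|_n+\|e^*(w)\|_n)\,dw$ for a large fixed $n$, and $C$ is independent of $M$ once $t\geq4M$. By stationarity $\eta$ does not depend on $x$. By $(f.1)$, $(f.3)$ and dominated convergence,
\[
\limsup_{\eps\to0}\eta\leq2\int\sup_{|r|,|y|\leq1}\bigl|k_{M+r}(w+y-(M+r)e_1)-g(w)\bigr|\,dw.
\]
The right hand side tends to zero as $M\to\infty$.
\end{proof}

\begin{lemma}\label{lem:adapt}
For $\G=\G_x^-$ and for $\G=\G_0^+$ we have $\|Z_t(x)-\mean[Z_t(x)\,|\,\G]\|_m\lesssim\eps^{d/2}t^{-d/2}$.
\end{lemma}
\begin{proof}
By \eqref{eq:key}, \eqref{eq:mom} and Lemma \ref{lem:dec},
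\begin{equation}\label{eq:D}
\|\mathcal D(s,z)\|_m\lesssim\chi_\infty(s)\,h_s(z)h_{t-s}(x-z).
\end{equation}
If $z_1<2$, then $|z-vs|\geq c(|z|+s)-C$. Since $(1+s)(1+t-s)\geq t$, this gives
\[
h_s(z)h_{t-s}(x-z)\lesssim t^{-d/2}(1+|z|+s)^{-d-1}.
\]
For these cubes we get $\|Z_t(x)-Z_t^z(x)\|_m\lesssim\eps^dt^{-d/2}(1+|z|)^{-d}$. The second inequality in \eqref{eq:burk} proves the claim for $\G_0^+$. For $\G_x^-$ exchange the roles of $(s,z)$ and $(t-s,x-z)$.
\end{proof}

\section{Local Central Limit Theorem}

Let $(t,x)$ be given in the original variables, with $x/t$ small and nonzero. Let $\theta$ be a maximizer in the definition of $I(x/t)$, and rescale with this $\theta$. Then $\eps\sim|x|/t$, the time becomes $\hat t:=\eps^2t$, and by \eqref{eq:H} the endpoint becomes $v\hat t$. Therefore
\begin{equation}\label{eq:W}
W_t(x)=(2\pi\hat t\,)^{d/2}\,q_{\hat t}(0,v\hat t\,).
\end{equation}
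Moreover $\eps^d\Ov(\hat t\,)$ is at most $C\eps^3\sqrt t$ if $d=2$, $C\eps^3\log t$ if $d=3$, and $C\eps^d$ if $d\geq4$. So for large $t$ and $|x|\leq r_d(t)$,
\begin{equation}\label{eq:scale}
\eps^d\Ov(\hat t\,)\lesssim(|x|/r_d(t))^3.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:range}]
(i) It is enough to show that $W_t(x)\to1$ in $L^m$ along any sequence with $t\to\infty$ and $|x|=o(r_d(t))$. We may assume that $|x|^2/t$ is either bounded or tends to infinity. In the first case the claim follows from $(f.1)$, $(f.3)$ and $I(u)\sim|u|^2/2$. In the second case $\eps\to0$ and $\hat t\to\infty$, and $\eps^d\Ov(\hat t\,)\to0$ by \eqref{eq:scale}. Take $T=\hat t$ and use the exponent $m+1$. By Lemma \ref{lem:flat} and \eqref{eq:var}, we may replace $q$ in \eqref{eq:W} first by $Z$ and then by $\bar Z$. Now \eqref{eq:allt} gives the limit.

(ii) By (i), $\mean W_t(x)\to1$ uniformly in the given range. So we have to show that $p_t^\omega(0,x)/\bar p_t(x)\to1$ uniformly, almost surely. For $|x|\leq4\sqrt t$ this follows from $(f.3)$.

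Fix a small $\rho$ and a density $f$ supported in $B(0,\rho)$. Consider the points $(t,x)\in\mathbb N\times\Z^d$ with $3\sqrt t\leq|x|\leq2t^{-\kappa}r_d(t)$, each with its own rescaling. For large $t$ we have $\hat t\geq1$ and $\eps^d\Ov(\hat t\,)\lesssim t^{-3\kappa}$. Apply \eqref{eq:var} with $T=\hat t$ and $m$ large, and then the Borel--Cantelli lemma. Almost surely, for all but finitely many of these points,
\[
|Z_s(v\hat t\,)-\bar Z_s(v\hat t\,)|\leq\rho\,\hat t^{\,-d/2}\qquad\text{for }s=\hat t\text{ and }s=\hat t+2.
\]
Let $(t',x')$ be within distance $d$ of $(t,x)$. For large $t$ its rescaled image lies in $Q_\rho$. Use \eqref{eq:harnack}, both pathwise and in expectation, together with Corollary \ref{cor:annealed}. At this image we get
\[
|q-\bar q|\leq C\rho^\alpha\hat t^{\,-d/2},\qquad\bar q\geq\bigl((2\pi)^{-d/2}\mean W_t(x)-C\rho^\alpha\bigr)\hat t^{\,-d/2},
\]
with $C$ independent of $\rho$. Since $q/\bar q=p_{t'}^\omega(0,x')/\bar p_{t'}(x')$, we conclude by letting $\rho\to0$ along a sequence.
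\end{proof}

\subsection{The equation at the critical scale}\label{sec:critical}

We now take $\theta=\eps e_1$ in the original coordinates. Define
\[
\Xi_z:=\eps^{-d}\int\nabla\psi\cdot(a-a^z)\nabla\psi^z\,dw,\qquad
\xi_z:=\mean\bigl[\Xi_z\,\big|\,\omega_{z'}:z'\preceq z,\ |z'-z|\leq1\bigr].
\]
The variable $\Xi_z$ is a translate of $\Xi$, and it has all moments by $(f.4)$. It changes sign when $\omega_z$ is exchanged with its copy. Hence the $\xi_z$ are martingale differences for $(\F_z)$. Also, $\xi_z$ is independent of $\G_z^-$, and $\sigma_\eps^2:=\mean[\xi_z^2]\to\sigma^2$ by martingale convergence. For a random field $F_s(z)$ put
\[
(\A F)_t(x):=\eps^d\sum_z\xi_z\int_1^t\mean[F_s(z)\,|\,\G_z^-]\,\bar Z_{t-s}(x-z)\,ds.
\]
By orthogonality and independence,
\begin{equation}\label{eq:iso}
\|(\A F)_t(x)\|_2^2=\sigma_\eps^2\,\eps^{2d}\sum_z\Bigl\|\int_1^t\mean[F_s(z)\,|\,\G_z^-]\,\bar Z_{t-s}(x-z)\,ds\Bigr\|_2^2.
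\end{equation}
Fix $L\geq1$, let $T=T_\eps\geq1$ satisfy $\eps^d\Ov(T)\leq c_6$, and set
\[
\tn F:=\sup_{1\leq t\leq LT}\sup_x\frac{\|F_t(x)\|_2}{e^{t/T}\tilde h_t(x)}.
\]
By \eqref{eq:iso} and Lemma \ref{lem:conv},
\begin{equation}\label{eq:contr}
\tn{\A F}\leq C(\eps^d\Ov(T))^{1/2}\tn F,
\end{equation}
with $C$ independent of $L$.

\begin{proposition}\label{prop:mild}
As $\eps\to0$ we have $\tn{Z-\bar Z-\A Z}\to0$.
\end{proposition}
\begin{proof}
Let $1\leq t\leq LT$. By \eqref{eq:duhamel}, $(Z-\bar Z-\A Z)_t(x)$ is the sum over $z$ of the martingale differences $\eps^d\int_0^t\mathcal E(s,z)\,ds$, where
\[
\mathcal E(s,z):=\mean[\mathcal D(s,z)\,|\,\F_z]-1_{\{s\geq1\}}\,\xi_z\,\mean[Z_s(z)\,|\,\G_z^-]\,\bar Z_{t-s}(x-z).
\]
By \eqref{eq:D} and \eqref{eq:mom},
\begin{equation}\label{eq:E1}
\|\mathcal E(s,z)\|_2\lesssim\chi_\infty(s)h_s(z)h_{t-s}(x-z).
\end{equation}
We claim that, as $\eps\to0$ and $\bar s\to\infty$, uniformly in $x$ and $z$,
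\begin{equation}\label{eq:E2}
\|\mathcal E(s,z)\|_2=o\bigl(s^{-d/2}(t-s)^{-d/2}\bigr).
\end{equation}

First we identify the gradients in $\mathcal D$. Fix $r\leq1/4$ and apply Lemma \ref{lem:lip} to
\[
\varphi(w):=e^{z_1-w_1}u_s(w)-Z_s(z)\bigl(1-\psi(w)+\psi(z)\bigr).
\]
Since $\psi$ is harmonic, $|\nabla\cdot a\nabla\varphi|\lesssim U(s,z)$ on $B(z,1/2)$ by $(f.2)$. On $B(z,r+4d\eps)$,
\[
|\varphi|\lesssim\sup_{B(z,1)}|u_s-Z_s(z)|+Z_s(z)\Bigl((r+\eps)^2+\sup_{w\in B(z,1)}|\psi(w)-\psi(z)-w_1+z_1|\Bigr).
\]
By Lemma \ref{lem:flat}, $(f.4)$ and H\"older's inequality, the $L^5$ norm of $\|\nabla\varphi\|_{2,D_z}$ is at most $C(r+r^{-1}o(1))s^{-d/2}$. As $r$ is arbitrary,
\[
\Bigl\|\,\bigl\|\nabla(e^{z_1-w_1}u_s)+Z_s(z)\nabla\psi\bigr\|_{2,D_z}\Bigr\|_5=o(s^{-d/2}).
\]
In the same way,
\[
\Bigl\|\,\bigl\|\nabla(e^{w_1-z_1}u^{*,z}_{t-s})-Z^z_{t-s}(z,x)\nabla\psi^z\bigr\|_{2,D_z}\Bigr\|_5=o((t-s)^{-d/2}).
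\]
So, up to an error as in \eqref{eq:E2}, $\mathcal D(s,z)$ equals $Z_s(z)\,\Xi_z\,Z^z_{t-s}(z,x)$.

Next we make these three factors independent. By Lemma \ref{lem:adapt}, we may replace the first by $\mean[Z_s(z)\,|\,\G_z^-]$ and the last by $\mean[Z_{t-s}(z,x)\,|\,\G_z^+]$. We replace $\Xi_z$ by its conditional expectation given the cubes with $|z'-z|\leq1$ and the copy of $\omega_z$. By martingale convergence this last change is $o(1)$ in $L^{10}$. The conditional expectation of the new product given $\F_z$ is exactly $\xi_z\mean[Z_s(z)\,|\,\G_z^-]\bar Z_{t-s}(x-z)$. This proves \eqref{eq:E2}.

Let $\eta>0$ and take the geometric mean of \eqref{eq:E1} and \eqref{eq:E2}. There is $s_0\geq1$ such that $\|\mathcal E(s,z)\|_2\leq\eta\,\tilde h_s(z)\tilde h_{t-s}(x-z)$ for $\bar s\geq s_0$ and small $\eps$. For $\bar s<s_0$ we use \eqref{eq:E1} and $\chi_\infty\leq e\chi_{s_0}$. By orthogonality and Lemma \ref{lem:conv},
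\[
\tn{Z-\bar Z-\A Z}^2\lesssim\eps^d\Ov(s_0)+\eta^2\eps^d\Ov(T).
\]
Let $\eps\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Application to dimensions two and three}

\begin{proof}[Proof of Theorem \ref{thm:kpz}]
(i) Let $N:=\eps^{-4}$. After rescaling, the time is $Nt$ and the endpoint is $x=Ntv+\sqrt N(r,y)$. Take $T=cN$, with $c$ so small that $\eps^2\Ov(T)\leq c_6$ and the factor in \eqref{eq:contr} is at most $1/2$. Take $L$ large enough to cover the finitely many times under consideration. By Lemma \ref{lem:flat}, $N\bar q_{Nt}(x)\to\varrho_t(r)\varrho_t(y)$, and it suffices to show that $NZ_{Nt}(x)$ converges to $\varrho_t(r)\mathcal Z(t,y)$.

By Proposition \ref{prop:mild} and \eqref{eq:contr}, for every $n$,
\begin{equation}\label{eq:series}
\limsup_{\eps\to0}\tn{Z-\textstyle\sum_{k\leq n}\A^k\bar Z}\lesssim2^{-n}.
\end{equation}
The conditional expectation given $\G_z^-$ keeps the martingale differences with $z_1'\leq z_1-2$ and annihilates the others. Hence
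\[
N(\A^k\bar Z)_{Nt}(x)=\mathcal I_k(G_k),\qquad\mathcal I_k(G):=\eps^{4k}\sum G(z^1,\dots,z^k)\,\xi_{z^1}\cdots\xi_{z^k},
\]
where the sum runs over the tuples with $z_1^i\leq z_1^{i+1}-2$ for $1\leq i<k$, and
\[
G_k:=N^{1+k/2}\int_{1\leq s_1\leq\dots\leq s_k\leq Nt}\ \prod_{i=1}^{k+1}\bar Z_{s_i-s_{i-1}}(z^i-z^{i-1})\,ds_1\cdots ds_k.
\]
Here $(s_0,z^0)=(0,0)$ and $(s_{k+1},z^{k+1})=(Nt,x)$. As in \eqref{eq:iso},
\begin{equation}\label{eq:isok}
\|\mathcal I_k(G)\|_2^2=\sigma_\eps^{2k}\,\eps^{8k}\sum G^2.
\end{equation}

Introduce coordinates $(t_i,y_i)$ by $z^i=Nt_iv+\sqrt Ny_ie_2$. In these coordinates a lattice cell has area $\eps^8/v_1$. For a rectangle $A$ let $\mathcal W_\eps(A):=\eps^4\sum\xi_z$, the sum being over the $z$ with coordinates in $A$. By orthogonality,
\[
\mean[\mathcal W_\eps(A)\mathcal W_\eps(A')]\to\sigma^2|A\cap A'|.
\]
Group the points $z$ into unit squares. This writes $\mathcal W_\eps(A)$ as a sum of $O(\eps^{-6})$ centered variables with a bounded range of dependence, each of $L^4$ norm $O(\eps^3)$ by Burkholder's inequality. By the central limit theorem for such arrays, $\mathcal W_\eps$ converges to $\sigma\mathcal W$ in finite dimensional distributions.

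We turn to the kernels. For $\kappa>0$ let $G_k^\kappa$ be the part of $G_k$ where all $s_i-s_{i-1}\geq\kappa N$. The remainder is bounded by a sum of $k+1$ kernels, in each of which one copy of $\A$ is restricted to $\bar s\leq\kappa N$. By Lemma \ref{lem:conv}, the restricted operator has norm at most $C(\eps^2\Ov(\kappa N))^{1/2}\lesssim\kappa^{1/4}$. Hence
\begin{equation}\label{eq:trunc}
\|\mathcal I_k(G_k-G_k^\kappa)\|_2\leq C_k\kappa^{1/4}.
\end{equation}
In $G_k^\kappa$ substitute $s_i=Nt_i-\sqrt Nr_i$, so that $z^i-vs_i=\sqrt N(r_iv+y_ie_2)$. Put $(t_0,r_0,y_0)=0$ and $(t_{k+1},r_{k+1},y_{k+1})=(t,r,y)$. By \eqref{eq:allt} and Lemma \ref{lem:flat}, the $i$-th factor multiplied by $N$ converges to
\[
\varrho_{t_i-t_{i-1}}(r_i-r_{i-1})\,\varrho_{t_i-t_{i-1}}(y_i-y_{i-1}).
\]
By Corollary \ref{cor:annealed} it is dominated by $C_\kappa(1+|r_i-r_{i-1}|+|y_i-y_{i-1}|)^{-6}$. In addition $|r_i|\geq\sqrt N\,\mathrm{dist}(t_i,[0,t])$. We integrate over the $r_i$ and use dominated convergence. Seen as a step function of the $(t_i,y_i)$, the kernel $G_k^\kappa$ converges in $L^2$ to
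\[
\varrho_t(r)\prod_{i=1}^{k+1}1_{\{t_i-t_{i-1}\geq\kappa\}}\,\varrho_{t_i-t_{i-1}}(y_i-y_{i-1}).
\]
This limit can be approximated in $L^2$ by linear combinations of indicators of $A_1\times\dots\times A_k$, where the rectangles $A_i$ have ordered and separated time intervals. For such an indicator and small $\eps$, $\mathcal I_k$ equals $\prod_i\mathcal W_\eps(A_i)$. By \eqref{eq:isok} and \eqref{eq:trunc}, it follows that $\mathcal I_k(G_k)$ converges in law to
\[
\varrho_t(r)\,\sigma^k\int_{0<t_1<\dots<t_k<t}\ \prod_{i=1}^{k+1}\varrho_{t_i-t_{i-1}}(y_i-y_{i-1})\prod_{i=1}^k\mathcal W(dt_i,dy_i),
\]
jointly for finitely many $k$ and $(t,r,y)$. These are the terms of the chaos series of $\varrho_t(r)\mathcal Z(t,y)$, which converges in $L^2$. Together with \eqref{eq:series} this proves (i).

(ii) Here $\hat t=\exp(b\eps^{-3})$, and \eqref{eq:W} holds because $H$ is convex. Take $T=\hat t$, so that $\eps^3\Ov(T)\to b$, and assume $b<c_6$. The bound in $L^6$ is \eqref{eq:mom}, and the mean tends to one by Lemma \ref{lem:flat}. By the same lemma and Proposition \ref{prop:mild}, the variance equals $(2\pi\hat t\,)^3\|(\A Z)_{\hat t}(v\hat t\,)\|_2^2+o(1)$. By \eqref{eq:iso} and Jensen's inequality,
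\[
\|(\A Z)_{\hat t}(v\hat t\,)\|_2^2\geq\sigma_\eps^2\eps^6\sum_z\Bigl(\int_1^{\hat t}\bar Z_s(z)\bar Z_{\hat t-s}(v\hat t-z)\,ds\Bigr)^2.
\]
Consider $z=rv+z'$ with $z'\perp v$, $|z'|\leq\sqrt r$ and $C\leq r\leq\hat t/4$. Restricting to $|s-r|\leq\sqrt r$ and using \eqref{eq:allt}, we see that the integral is at least $cr^{-1}\hat t^{\,-3/2}$. The right hand side is therefore at least
\[
c\,\sigma_\eps^2\,\eps^3\,\hat t^{\,-3}\int_C^{\hat t/4}\frac{dr}r=(c\sigma^2b+o(1))\,\hat t^{\,-3}.\qedhere
\]
\end{proof}

\appendix

\section{Cut times of a Random Walk}

The following lemma is the classical regeneration argument \cite{SZ}, in the simple case of independent steps.

\begin{lemma}\label{lem:iid}
Consider an infinite path of i.i.d.\ steps with density $e^{y_1-1/2}P_j(0,y)$, where $\eps=0$. The probability that it has no cut time in $[n,n+k]$ is at most $Ce^{-ck}$, uniformly in $n$.
\end{lemma}
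\begin{proof}
The steps have mean displacement $e_1$, and their sizes have all exponential moments. The lag $g_n:=S_n-Y_n^1\geq0$ is a Markov chain. For small $c$ it satisfies $E[e^{cg_{n+1}}\,|\,g_n]\leq\gamma e^{cg_n}+C$ with some $\gamma<1$. From a bounded set it reaches $0$ after a bounded number of steps with label $1$. Hence $\sup_nE[e^{cg_n}]<\infty$, and the time to reach $0$ from $g$ has an exponential moment bounded by $Ce^{cg}$.

Suppose $g_i=0$. Let $D$ be the number of further steps until a shadow first reaches strictly to the left of $Y_i^1$. If $D=\infty$, then $i$ is a cut time. Chernoff's bound gives $P(D=k)\leq Ce^{-ck}$. It also gives $P(D=\infty)>0$, if we begin with many steps with label $1$.

If $D<\infty$, we wait until the lag vanishes again and make a new attempt. On this event $g_{i+D}$ is at most twice the total size of the $D$ steps, so the duration of a failed attempt has an exponential tail. The attempts are i.i.d., and the number of failures is geometric. Starting the procedure at time $n$ proves the lemma.
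\end{proof}

\section{Positivity of the Variance}\label{app:sigma}

\begin{lemma}
Let $a^\omega=\beta_1\mathrm{Id}$ on the union of the unit balls centered at the Poisson points, and $a^\omega=\beta_0\mathrm{Id}$ elsewhere, where $\beta_1>\beta_0>0$ and the intensity is positive. Then $\sigma>0$.
\end{lemma}
\begin{proof}
The law is isotropic, so $(a.3)$ holds after multiplying $a^\omega$ by a constant. We work in the original variables. Let $w$, with $\nabla w\in L^2(\R^d)$, solve $-\nabla\cdot a'\nabla w=\nabla\cdot(a'-a^\omega)\nabla\psi$. The function $\psi+w-\psi'$ is $a'$-harmonic and sublinear in mean square. By Caccioppoli's inequality and $(f.4)$ it is constant. Thus $\nabla\cdot a^\omega\nabla w=-\nabla\cdot(a'-a^\omega)\nabla\psi'$, and testing with $w$ gives
\[
-\Xi=\int\nabla\psi'\cdot(a'-a^\omega)\nabla\psi'\,dx+\int\nabla w\cdot a^\omega\nabla w\,dx.
\]
Let $O\in\F_0$ be the event that $\omega$ has no point in $[0,1)^d$. On $O$ we have $a'\geq a^\omega$, so $\Xi\leq0$. With positive probability $O$ occurs and $a'>a^\omega$ on a nonempty open set.

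The gradient of $\psi'$ cannot vanish on an open set. Indeed, $\psi'$ is harmonic off a locally finite family of spheres. If it is constant on one side of a smooth piece of interface, then the transmission conditions and unique continuation make it constant on the other side. So it would be constant everywhere, which is impossible. It follows that $\mean[\Xi1_O]<0$, and hence $\mean[\Xi\,|\,\F_0]$ does not vanish identically.
\end{proof}

\end{document}
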